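\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amssymb}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\s}{\mathfrak s}
\newcommand{\cO}{\mathcal O}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\AH}{\operatorname{AH}}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem*{conj}{Conjecture}

\begin{document}

\title{The Ozsv\'ath--Szab\'o conjecture on $HF^\infty$ is false}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Ozsv\'ath and Szab\'o conjectured that the spectral sequence computing $HF^\infty$ of a closed three-manifold has only one nonzero differential, $d_3$, given by the triple cup product. We disprove this over $\Z$ and over $\F_p$ for every prime $p$. We also determine exactly which differentials occur: $d_r$ is nonzero at $p$ for some three-manifold if and only if $r=3+2m(p-1)$ with $m\ge0$. In particular, every odd differential $d_5,d_7,\dots$ occurs over $\Z$, and $HF^\infty$ need not be isomorphic to Mark's cup homology. For an explicit cup product form with $b_1=14$, the two groups have mod $2$ dimensions $2560$ and $2592$ in each degree.
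\end{abstract}

\maketitle

\section{Introduction}

Let $Y$ be a closed connected oriented $3$-manifold with a torsion spin$^c$ structure $\s$. Put
\[
H=H^1(Y;\Z),\qquad b=b_1(Y),\qquad V=\operatorname{Hom}(H,\Z),\qquad \Lambda=\Lambda^*V,
\]
and let $\mu_Y\in\Lambda^3V$ be the triple cup product form. For a coefficient ring $\kappa$ there is a universal coefficient spectral sequence
\begin{equation}\label{ss}
E^2=\Lambda^*H\otimes\kappa[U,U^{-1}]\ \Longrightarrow\ HF^\infty(Y,\s;\kappa),
\end{equation}
in which $d_r$ lowers the exterior degree by $r$. The even differentials vanish for degree reasons.

\begin{conj}[Ozsv\'ath--Szab\'o {\cite[Conjecture 4.10]{OSplumb}}]
The differential $d_3$ is contraction with $\mu_Y$, and $d_r=0$ for all $r>3$.
\end{conj}

Mark \cite{Mark} introduced the \emph{cup homology} $HC^\infty(Y;\kappa)$ as the conjectural $E^\infty$ page. It is the homology of $\Lambda^*H\otimes\kappa[U,U^{-1}]$ under $U^{-1}$ times contraction with $\mu_Y$.

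\subsection*{Previous results}
Kronheimer and Mrowka \cite[\S35]{KM} proved the analogous statement for the monopole group $\overline{HM}$ in characteristic zero. Since $HF^\infty\cong\overline{HM}$ for torsion $\s$ \cite{KLT}, this gives $HF^\infty\cong HC^\infty$ over $\Q$. Lidman showed that $HF^\infty$ is determined by the cohomology ring \cite{Lid1}. His preprint \cite{Lid2} states that $HF^\infty\cong HC^\infty$ over $\F_2$.

Lin and Miller Eismeier \cite{LME} computed $\overline{HM}$ over $\Z$ as the homology of an explicit ``extended cup complex''. They asked whether the result is always isomorphic to cup homology, and singled out the possibility of a nonzero $d_7$ in characteristic $3$. Faulkner Valiente and Miller Eismeier \cite{FME}, building on \cite{JM}, proved the integral isomorphism for $\Sigma_g\times S^1$. After millions of computer calculations produced no counterexample, they conjectured that $HF^\infty(Y,\s;\Z)\cong HC^\infty(Y;\Z)$ for all $Y$ \cite[Conjecture 2]{FME}.

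\subsection*{New results}
Both conjectures are false, and they fail at every prime.

\begin{mainthm}\label{A}
Let $p$ be a prime and $r\ge2$. The following are equivalent.
\begin{enumerate}
\item For some $(Y,\s)$, the differential $d_r$ in \eqref{ss} is nonzero over $\F_p$.
\item For some $(Y,\s)$, the integral differential $d_r$ is nonzero after localizing at $p$.
\item $r=3+2m(p-1)$ for some integer $m\ge0$.
\end{enumerate}
For each $m\ge1$, a single manifold $Y$ with $b_1(Y)=(m+1)(4p-1)$ satisfies both (1) and (2). For this manifold,
\[
\dim HF^\infty_i(Y,\s;\F_p)<\dim HC^\infty_i(Y;\F_p)\quad\text{in every degree }i.
\]
Consequently $HF^\infty(Y,\s;\Z)$ and $HC^\infty(Y;\Z)$ are not isomorphic, either as relatively graded groups or as $\Z[U,U^{-1}]$-modules.
\end{mainthm}

Taking $p=2$, every odd $r\ge5$ occurs as the length of a nonzero integral differential, on a manifold with $b_1=7(r-1)/2$. Since $d_r=0$ for $r>b_1$, the spectral sequence can last as long as possible, up to a constant factor.

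Our smallest example has the following form in $14$ variables. Juxtaposition denotes the wedge product.
\begin{equation}\label{mu14}
\mu_{14}=e\sum_{i=1}^3(u_iv_i+u_i'v_i')+e'\sum_{i=1}^3(u_iv_i'+u_i'v_i+u_i'v_i').
\end{equation}
Recall that every integral $3$-form is realized by a $3$-manifold \cite{Sul}.

\begin{mainthm}\label{B}
If $b_1(Y)=14$ and $\mu_Y=\mu_{14}$, then in every degree
\[
\dim HF^\infty_i(Y,\s;\F_2)=2560,\qquad \dim HC^\infty_i(Y;\F_2)=2592.
\]
For the connected sum of $N$ copies of $Y$, the ratio of the two dimensions is $(80/81)^N$.
\end{mainthm}

Theorem \ref{B} contradicts \cite[Theorem 1.1]{Lid2}. For this reason, Section \ref{check} gives a short independent proof that the two dimensions differ, using only the published results \cite{LME,KLT}.

We also give a correct replacement for the conjecture. From now on we set $U=1$ and work with $\Z/2$-graded complexes, which loses no information. We identify $\Lambda^jV$ with $\Lambda^{b-j}H$ by a volume form, so that contractions become wedge products. Overall signs of differentials depend on conventions, and we allow $U$ to be replaced by $-U$ once and for all. Let $e_1,\dots,e_b$ be a basis of $V$, and let $\iota_i$ be the odd derivation $\partial/\partial e_i$ of $\Lambda$.

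\begin{mainthm}\label{C}
Put $\Phi_i(x)=x+e_i\big(\exp(\iota_ix)-1-\iota_ix\big)$ and $x_Y=\Phi_b\cdots\Phi_1(\mu_Y)$.
\begin{enumerate}
\item The form $x_Y$ is integral. For $\kappa=\Z$ or $\F_p$, the complex $(\Lambda\otimes\kappa,\,x_Y\wedge)$ computes $HF^\infty(Y,\s;\kappa)$, and its filtration by exterior degree gives \eqref{ss}. In particular, $d_3$ is as conjectured.
\item Over $\Z_{(p)}$ or $\F_p$, we have $d_r=0$ unless $r\equiv3\pmod{2(p-1)}$. The first higher differential $d_{2p+1}$ is the map on cup homology given by multiplication by
\[
-\frac1p\sum_{i=1}^b e_i\,(\iota_i\mu_Y)^p\ \in\ \Lambda^{2p+1}V .
\]
\end{enumerate}
\end{mainthm}

Part (1) is the Heegaard Floer counterpart of the main theorem of \cite{LME}. We prove it within Heegaard Floer theory, because we need to identify the spectral sequence \eqref{ss} itself and not just its limit.

\subsection*{Method}
The mod $p$ operation $\omega\mapsto\omega^p/p$ raises scalars to the $p$th power. We obtain $\mu_Y$ by restriction of scalars from a number ring in which $p$ is inert. After extending scalars, $\mu_Y$ splits into Galois conjugate summands, and the cup complex is a tensor product. The higher differentials couple each factor to the next one through Frobenius, and this coupling makes them nonzero.

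The use of a rational characteristic class to determine an integral twisting follows \cite{LME}. The bordism argument in Section \ref{floer} follows Cochran, Gerges and Orr \cite{CGO}, whose work was applied to $HF^\infty$ in \cite{Lid1}. The examples are related to the known difference between the group and Lie tensor products of modules over a truncated polynomial ring; see \cite{CI}.

\section{A short independent check}\label{check}

Nothing in this section is used later. By \cite[Theorem A]{LME} and \cite{KLT}, the group $HF^\infty(Y,\s;\Z)$ is the homology of $\Lambda$ under multiplication by $\mu+\mu^{\circ2}+\mu^{\circ3}+\cdots$. Here $\mu=\mu_Y$, and $\mu^{\circ n}$ has degree $2n+1$. If $\mu=\sum\mu_Ie_I$, then modulo $2$
\[
\mu^{\circ2}=\sum_{\{I,J\}:\ |I\cap J|=1}\mu_I\mu_J\,e_{I\cup J}.
\]
To show that $\dim HF^\infty_i<\dim HC^\infty_i$ over $\F_2$, it therefore suffices to show that $\mu^{\circ2}$ acts nontrivially on the homology of $(\Lambda\otimes\F_4,\mu\wedge)$.

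Write \eqref{mu14} as $\mu=e\omega+e'\omega'$. Let $\gamma$ be the divided square on $2$-forms. It vanishes on decomposable forms, and it satisfies $\gamma(a+a')=\gamma(a)+aa'+\gamma(a')$ and $\gamma(\lambda a)=\lambda^2\gamma(a)$. Then
\[
\mu^{\circ2}=e\,\gamma(\omega)+e'\gamma(\omega')+(\text{a multiple of }ee').
\]
The matrix $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$ has distinct eigenvalues $\theta,\theta^2\in\F_4$, with $\theta+\theta^2=1$. Diagonalizing it gives a new basis in which
\[
\omega=\eta+\bar\eta,\qquad \omega'=\theta\eta+\theta^2\bar\eta,\qquad
\eta=\sum_{i=1}^3\alpha_i\beta_i,\qquad \bar\eta=\sum_{i=1}^3\bar\alpha_i\bar\beta_i .
\]
Thus $\mu=(e+\theta e')\eta+(e+\theta^2e')\bar\eta$. Since $\eta^2=0$, the form $\mu$ annihilates both
\[
z=(e+\theta e')\,\bar\alpha_1\bar\alpha_2\bar\alpha_3\qquad\text{and}\qquad z'=\eta\,\bar\beta_1\bar\beta_2\bar\beta_3 .
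\]
On the other hand,
\[
\mu^{\circ2}z=(e+\theta^2e')\gamma(\eta)\,z=ee'\,\gamma(\eta)\,\bar\alpha_1\bar\alpha_2\bar\alpha_3 .
\]
As $\gamma(\eta)\eta=3\prod_i\alpha_i\beta_i$, the product $\mu^{\circ2}zz'$ is the volume form. So $\mu^{\circ2}z$ is not a multiple of $\mu$, as required.

\section{Complexes with homology of rank one}\label{alg}

In this section $H$ is any free abelian group of rank $b$, with dual $V$. Let $T_1,\dots,T_b$ be a basis of $H$, written multiplicatively in the group ring. Let $k$ be a Noetherian domain of characteristic zero, and put
\[
S=k[[H]]=k[[T_1-1,\dots,T_b-1]],\qquad \Lambda_k=\Lambda\otimes k .
\]
The augmentation ideal $I\subset S$ satisfies $I/I^2=H\otimes k$. Complexes are $\Z/2$-graded, and we ignore overall shifts of parity.

A \emph{coordinate} over $k$ is an element $\tau\in I\otimes V$ that reduces modulo $I^2$ to the canonical element of $H\otimes V\otimes k$. If $\tau=\sum t_ie_i$ in some $k$-basis $e_i$ of $V\otimes k$, then $S=k[[t_1,\dots,t_b]]$.

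For an odd form $x=x_3+x_5+\cdots\in\Lambda_k$, with $x_j$ of degree $j$, define
\[
K(\tau,x)=\big(S\otimes\Lambda,\ (x-\tau)\wedge\big).
\]
It is filtered by the subcomplexes $F^j=S\otimes\Lambda^{\ge j}$. For $x=0$ it is the Koszul resolution of $k=S/I$. By the spectral sequence of the filtration, its homology is $k$ for every $x$, generated by a volume form $\vol$.

\begin{lemma}\label{normal}
Let $C$ be a complex of $S$-modules whose total homology is isomorphic to $S/I$. For each coordinate $\tau$, there is a unique $x=x(C,\tau)$ for which an $S$-linear quasi-isomorphism $K(\tau,x)\to C$ exists.
\end{lemma}

\begin{proof}
\emph{Existence.} The differential on $F^{b-n}$ involves only the part $x_{\le n}$ of $x$. We construct $x_{\le n}$ and a chain map $\phi\colon F^{b-n}\to C$ by induction on $n$. For $n=0$, let $\phi(\vol)$ be a cycle generating the homology.

Let $n\ge1$, and let $\alpha$ be a basis monomial of $\Lambda^{b-n}$. Then $(x_{<n}-\tau)\alpha$ is a cycle in $F^{b-n+1}$. Its image under $\phi$ has homology class $c_\alpha[\phi(\vol)]$ for some $c_\alpha\in k$. We have $c_\alpha=0$ for even $n$ by parity, and for $n=1$ because $I$ kills the homology. Define $x_n$ by requiring $x_n\alpha=-c_\alpha\vol$ for all $\alpha$. Then $\phi((x_{\le n}-\tau)\alpha)$ is a boundary, and we let $\phi(\alpha)$ be a primitive of it. The final map sends a generator of homology to a generator.

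\emph{Uniqueness.} Suppose that both $x$ and $y$ work. The complex $K(\tau,x)$ has a finite filtration whose quotients are free modules with zero differential. Hence $\operatorname{Hom}_S(K(\tau,x),-)$ preserves quasi-isomorphisms, and there is an even quasi-isomorphism $f\colon K(\tau,x)\to K(\tau,y)$.

Let $\delta$ be the graded commutator with $\tau$ on $\operatorname{End}_S(S\otimes\Lambda)$. Its homology is $\operatorname{Ext}_S(k,k)=\Lambda_k$, represented by multiplication operators.

Write $f=a+g$, where $a$ is multiplication by an even element of $\Lambda_k$; initially $a=0$. Decompose $g$ according to the shift in exterior degree, and let $g_j$ be its lowest component. The chain map equation reads
\[
(y-x)a+yg-gx=\delta g .
\]
Its component of degree $j+1$ is $((y-x)a)_{j+1}=\delta g_j$. The left side has matrix entries in $k$ and the right side has entries in $I$, so both vanish. Hence $g_j=a'+\delta h$ with $a'\in\Lambda_k^j$ and $h$ of degree $j-1$.

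Add the null-homotopic map $(y-\tau)h+h(x-\tau)$ to $f$, and replace $a$ by $a+a'$. This increases $j$. After finitely many steps $f=a$, so $(y-x)a=0$. The constant term of $a$ is a unit, since $f(\vol)$ generates the homology. Thus $a$ is invertible and $x=y$.
\end{proof}

\begin{lemma}[Change of coordinate]\label{change}
Write $\tau=\sum t_ie_i$ in any $k$-basis of $V\otimes k$, and let $x=x(C,\tau)$. If $h=h(t_1,\dots,t_b)\in I^2$, then
\[
x(C,\tau+he_j)=x+h(\iota_1x,\dots,\iota_bx)\,e_j .
\]
\end{lemma}

\begin{proof}
The forms $w_i=\iota_ix$ are even and nilpotent. Write $h(w)-h(t)=\sum q_i(w_i-t_i)$, where the $q_i$ are power series in $t$ and $w$ without constant term. The operator $D=(x-\tau)\wedge$ satisfies $\iota_iD+D\iota_i=w_i-t_i$. Put $N=e_j\sum q_i\iota_i$. Then
\[
ND-DN=\Delta,\qquad\text{where }\Delta=(h(w)-h(t))\,e_j\wedge .
\]
Also $\Delta N=0$, because $e_j^2=0$. It follows that $(1+N)D=(D+\Delta)(1+N)$.

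Modulo $I$, the operator $N$ raises exterior degree, so $1+N$ is invertible. It is therefore an isomorphism $K(\tau,x)\to K(\tau+he_j,\,x+h(w)e_j)$.
\end{proof}

For the rest of this section, $C$ is a complex of free $\Z[H]$-modules whose total homology is $\Z$ with trivial $H$-action. Since $S$ is flat over $\Z[H]$, Lemma \ref{normal} applies to $C_k=C\otimes_{\Z[H]}S$. By uniqueness, $x(C_k,\tau)$ does not change when $k$ is enlarged, so we denote it by $x(C,\tau)$. In particular, \emph{if $\tau$ is defined over $k$, then $x(C,\tau)$ lies in $\Lambda_k$, and it may be computed over the fraction field of $k$.}

Let $e_i$ be the basis dual to $T_i$. Over $\Q$, the coordinate
\[
\tau_{\log}=\sum_i\log(T_i)\,e_i
\]
is independent of the basis. Define $\ch(C)=x(C,\tau_{\log})\in\Lambda_\Q$.

\begin{lemma}\label{restrict}
Let $H'\subset H$ be a direct summand, and let $C'$ be a complex of the same kind over $\Z[H']$. If there is a $\Z[H']$-linear quasi-isomorphism $C'\to C$, then $\ch(C')=\ch(C)|_{H'}$.
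\end{lemma}

\begin{proof}
Choose the basis so that $T_1,\dots,T_c$ span $H'$. Put $S'=\Q[[H']]$ and $x=\ch(C)$. Then
\[
S'\otimes\Lambda(e_1,\dots,e_c)\,e_{c+1}\cdots e_b\ \subset\ K(\tau_{\log},x)
\]
is an $S'$-subcomplex containing $\vol$. It is a copy of the complex $K(\tau_{\log},x|_{H'})$ for $H'$. So $x|_{H'}$ is the invariant of $C_\Q$ regarded as a complex of $S'$-modules. The induced map $C'_\Q\to C_\Q$ is an $S'$-linear quasi-isomorphism, so this invariant also equals $\ch(C')$.
\end{proof}

Let $P$ be the Koszul resolution of $\Z$ over $\Z[H]$. The \emph{universal coefficient spectral sequence} of $C$ over $\kappa$ is that of $P\otimes_{\Z[H]}C\otimes\kappa$, filtered by the degree in $P$. It converges to the homology of $C\otimes_{\Z[H]}\kappa$.

\begin{lemma}\label{compare}
Let $\tau$ be a coordinate over $k$, let $x=x(C,\tau)$, and let $\kappa$ be $k$ or $k/p$. Then $(\Lambda\otimes\kappa,x\wedge)$ computes the homology of $C\otimes_{\Z[H]}\kappa$. Its filtration by exterior degree gives the universal coefficient spectral sequence from $E^2$ on.
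\end{lemma}

\begin{proof}
Put $K=K(\tau,x)\otimes_k\kappa$. The maps $C\otimes\kappa\to C_k\otimes_k\kappa\leftarrow K$ are quasi-isomorphisms. For $\kappa=k/p$ this uses that the complexes over $k$ have no $p$-torsion. So we may compute the spectral sequence from $P\otimes_{\Z[H]}K$.

Give $P\otimes_{\Z[H]}K$ a second increasing filtration, by the degree in $P$ plus $b$ minus the exterior degree. Its $E^1$ page is the tensor product of the two Koszul resolutions. There are two filtered maps out of this filtered complex:
\begin{itemize}
\item the identity, to $P\otimes_{\Z[H]}K$ with its first filtration;
\item the augmentation of $P$, to $\Z\otimes_{\Z[H]}K=(\Lambda\otimes\kappa,x\wedge)$.
\end{itemize}
On $E^1$, each map is the augmentation of one of the two resolutions. So both are isomorphisms on $E^2=\operatorname{Tor}^{\kappa[H]}(\kappa,\kappa)$. The filtrations are finite, so both are isomorphisms on all later pages and on homology.
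\end{proof}

The identification of $E^2$ here does not depend on $\tau$. Indeed, two coordinates differ by a matrix over $S$ congruent to the identity modulo $I$, and its exterior powers identify the two Koszul resolutions.

\section{The twisted Heegaard Floer complex}\label{floer}

Let $C(Y,\s)$ be the complex $CF^\infty(Y,\s;\Z[H^1(Y)])$ with $U=1$. By definition, \eqref{ss} is its universal coefficient spectral sequence. We use the following published facts.

\begin{enumerate}
\item[(F1)] For the distinguished orientation system, $HF^\infty(Y,\s;\Z[H])\cong\Z[U,U^{-1}]$ with trivial $H$-action. Changes of Heegaard data induce $\Z[H][U]$-linear quasi-isomorphisms. See \cite[Theorem 10.12 and \S8]{OSprop}.

\item[(F2)] Let $W\colon Y_0\to Y_1$ consist of one $2$-handle attached along a rationally null-homologous knot, with $b_2^+(W)=0$. Suppose that a spin$^c$ structure on $W$ restricts to torsion structures $\s_0$ and $\s_1$. Then the cobordism chain map $C(Y_0,\s_0)\to C(Y_1,\s_1)$ is a quasi-isomorphism. It is linear with respect to the inclusion $H^1(Y_0)\cong H^1(W)\subset H^1(Y_1)$. See \cite[\S4.1]{BG}, and also \cite[Proposition 2.4]{LR} for $0$-surgery.

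\item[(F3)] For the torsion spin$^c$ structure, $HF^\infty(T^3;\Z)$ is $\Z^3$ in each degree \cite[Proposition 8.4]{OSabs}.
\end{enumerate}

We use only the existence of the chain maps in (F1) and (F2). No naturality statement or composition law over $\Z$ is needed. By (F1), the form $\ch(Y,\s)=\ch(C(Y,\s))$ is defined. If $H_1(Y)$ is torsion-free, there is just one torsion spin$^c$ structure, and we omit it from the notation.

\begin{lemma}\label{bordism}
Suppose that $H_1(Y')$ is torsion-free. An isomorphism $H^1(Y)\cong H^1(Y')$ that identifies $\mu_Y$ with $\mu_{Y'}$ also identifies $\ch(Y,\s)$ with $\ch(Y')$.
\end{lemma}

\begin{proof}
Both manifolds map to the torus $\mathbb T=K(V,1)$, surjectively on $\pi_1$. Their fundamental classes have the same image $\mu_Y\in H_3(\mathbb T)=\Omega_3^{SO}(\mathbb T)$. So there is a connected oriented cobordism $W\colon Y\to Y'$ over $\mathbb T$, built from $1$-, $2$- and $3$-handles.

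Close up the core of each $1$-handle by a path in $Y$, chosen so that the resulting circle is null-homotopic in $\mathbb T$. Surgery on this circle trades the $1$-handle for a $2$-handle, and the map to $\mathbb T$ extends. Treat the $3$-handles in the same way from the other end.

Now $W$ is the trace of surgery on a link in $Y$. Its components vanish in $V$, so they are rationally null-homologous. The rational linking matrix is nonsingular, since $b_1(Y')=b_1(Y)$. After handle slides, we may assume that all its leading principal minors are nonzero. To see this, take as first basis vector a primitive vector of nonzero square, and apply induction to the projection of the lattice onto its orthogonal complement.

Attach the handles in order, obtaining cobordisms $W_i\colon Y_{i-1}\to Y_i$. Every $Y_i$ has first Betti number $b$, so $H_1(Y_i;\Q)\to V\otimes\Q$ is an isomorphism. The attaching knots and their dual knots are therefore rationally null-homologous. It follows that restriction identifies each $H^1(Y_i)$ with $H^1(W)=H$.

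The structure $\s$ extends over $W$, since $H^3(W,Y)=0$. The extension is torsion on each $Y_i$, because
\[
\langle c_1\cup a,[Y_i]\rangle=\langle c_1\cup a,[Y]\rangle=0\qquad\text{for all }a\in H .
\]
The intersection form of $W_i$ has rank one. So (F2) applies either to $W_i\colon Y_{i-1}\to Y_i$ or to $-W_i\colon Y_i\to Y_{i-1}$. In both cases, Lemma \ref{restrict} shows that $\ch$ is the same at the two ends.
\end{proof}

\begin{lemma}\label{natural}
Let $X$ be a closed oriented $3$-manifold with $H_1(X)$ torsion-free. If $j\colon H^1(Y)\to H^1(X)$ is a split injection with $j^*\mu_X=\mu_Y$, then $j^*\ch(X)=\ch(Y,\s)$.
\end{lemma}

\begin{proof}
Let $H'\subset H^1(X)$ be a summand of corank one. Choose a knot $J\subset X$ representing a primitive class that annihilates $H'$. Let $X'$ be an integral surgery on $J$.

The meridian of $J$ is null-homologous in $X\setminus J$, since some surface has intersection number one with $J$. So $H_1(X')=H_1(X)/[J]$ is torsion-free, and $X$ is $0$-surgery on a null-homologous knot in $X'$. The trace $X'\to X$ identifies $H^1(X')$ with $H'$, and $\mu_{X'}$ with $\mu_X|_{H'}$.

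As in the previous proof, the torsion spin$^c$ structure on $X$ extends over the trace and is torsion on $X'$. By (F2) and Lemma \ref{restrict}, $\ch(X')=\ch(X)|_{H'}$. Repeat this step until the first cohomology is the image of $j$, and then apply Lemma \ref{bordism}.
\end{proof}

\begin{prop}\label{chern}
There is a universal sign $\epsilon$ such that $\ch(Y,\s)=\epsilon\mu_Y$ for all $(Y,\s)$.
\end{prop}

\begin{proof}
Let $X_N=\#^NT^3$. Its cup form is $\nu_1+\dots+\nu_N$, where $\nu_i$ is the volume form of the $i$th summand. By Lemma \ref{natural}, $\ch(X_N)$ is invariant under $SL_3(\Z)^N$ and under permutations of the summands.

The invariants of $SL_3(\Z)^N$ in $\Lambda_\Q$ form the exterior algebra on the $\nu_i$. A product of two or more of the $\nu_i$ changes sign when two of its factors are interchanged. Hence $\ch(X_N)=\epsilon_N\mu_{X_N}$ for some $\epsilon_N\in\Q$. Applying Lemma \ref{natural} with $Y=T^3$ gives $\epsilon_N=\epsilon_1=:\epsilon$.

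For $T^3$, Lemma \ref{change} shows that $x=\epsilon\nu_1$ also in the integral coordinate $\sum(T_i-1)e_i$. So $\epsilon\in\Z$. By Lemma \ref{compare} and (F3), the complex $(\Lambda,\epsilon\nu_1\wedge)$ has total homology $\Z^6$. This forces $\epsilon=\pm1$.

For general $Y$, write $\mu_Y=\sum_{i=1}^Nu_iv_iw_i$ with $u_i,v_i,w_i\in V$. By adding terms $e_j\wedge0\wedge0$, we may assume that these elements span $V$. They then define a split injection $j\colon H\to\Z^{3N}=H^1(X_N)$ with $j^*\mu_{X_N}=\mu_Y$. Lemma \ref{natural} finishes the proof.
\end{proof}

Replacing $U$ by $-U$ multiplies $x_{2n+1}$ by $(-1)^n$, so we may take $\epsilon=1$.

\begin{proof}[Proof of Theorem \ref{C}]
Let $g(s)=s+\cdots\in\Q[[s]]$, and put $\Phi_i^g(x)=x+e_i(g(\iota_ix)-\iota_ix)$. Start from Proposition \ref{chern} and apply Lemma \ref{change} once for each variable. This gives
\begin{equation}\label{formula}
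x\Big(C(Y,\s),\ \sum_i g(\log T_i)\,e_i\Big)=\Phi_b^g\cdots\Phi_1^g(\mu_Y).
\end{equation}
For $g(s)=\exp(s)-1$ the coordinate is defined over $\Z$, so Lemma \ref{compare} gives (1).

For (2), recall that the Artin--Hasse series
\[
\AH(t)=\exp\Big(\sum_{n\ge0}t^{p^n}/p^n\Big)
\]
has coefficients in $\Z_{(p)}$. Let $g$ be the compositional inverse of $\sum t^{p^n}/p^n$. Then $t_i=g(\log T_i)$ satisfies $T_i=\AH(t_i)$, so $\sum t_ie_i$ is a coordinate over $\Z_{(p)}$. Moreover,
\[
g(s)=s-s^p/p+\cdots\ \in\ s\,\Q[[s^{p-1}]].
\]
By induction on the number of operators applied, the form $x$ in \eqref{formula} has components only in degrees congruent to $3$ modulo $2(p-1)$. Its first two components are
\[
x_3=\mu_Y,\qquad x_{2p+1}=-\frac1p\sum_ie_i(\iota_i\mu_Y)^p .
\]
The second is integral, because the $p$th power of an integral $2$-form is divisible by $p!$.

Thus $x\wedge$ is homogeneous of degree $3$ for the exterior grading modulo $2(p-1)$, and the same holds for every $d_r$. This proves the vanishing statement. Finally, if $z$ is homogeneous and $\mu_Yz=0$, then $xz=x_{2p+1}z+(\text{higher terms})$. So $d_{2p+1}[z]=[x_{2p+1}z]$.
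\end{proof}

\section{Nonzero differentials}\label{examples}

Fix a prime $p$ and an integer $m\ge1$.

\subsection{The form}
Let $\cO=\Z[\theta]/(f)$, where $f$ is monic of degree $m+1$ and irreducible modulo $p$. Let $\varphi\colon\cO\to\Z$ take the coefficient of $1$ in the basis $1,\theta,\dots,\theta^m$. Put $H=\cO^{4p-1}$, and name its $\cO$-linear coordinate functions $e,u_1,v_1,\dots,u_{2p-1},v_{2p-1}$. Define an integral alternating $3$-form on $H$ by
\[
\mu=\varphi\circ\Big(e\wedge\sum_{i=1}^{2p-1}u_i\wedge v_i\Big),
\]
where the wedge products are taken over $\cO$. Let $Y$ be any $3$-manifold realizing $(H,\mu)$, and let $\s$ be any torsion spin$^c$ structure on it. Then $b_1(Y)=(m+1)(4p-1)$.

We work over $k=\cO\otimes\Z_p$, the unramified extension of $\Z_p$ of degree $m+1$. Let $L$ be its fraction field and $\sigma$ its Frobenius automorphism. The trace pairing of $k$ is perfect and $\varphi$ is nonzero modulo $p$, so $\varphi=\operatorname{Tr}(c\,\cdot)$ for a unit $c\in k$. Regard $e,u_i,v_i$ as maps $H\to k$, and rename $cv_i$ as $v_i$.

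For $\xi\in\{e,u_i,v_i\}$ and $j\in\Z/(m+1)$, put $\xi_j=\sigma^j\circ\xi$. These elements form a basis of $V\otimes k$, because the automorphisms of the field $k/p$ are linearly independent. In this basis,
\[
\mu=\sum_{j=0}^me_j\omega_j,\qquad \omega_j=\sum_{i=1}^{2p-1}y_{i,j},\qquad y_{i,j}=u_{i,j}v_{i,j}.
\]
The $y_{i,j}$ commute and have square zero.

The formal change of variables
\begin{equation}\label{cyclic}
s_j=\sum_{n\ge0}p^{-n}\,t_{j-n}^{\,p^n}\qquad\big(j\in\Z/(m+1)\big)
\end{equation}
is invertible over $\Q$. So there are unique polynomials $z_0,\dots,z_m$ in the square-zero elements $y_{i,j}$, without constant term, such that
\begin{equation}\label{zdef}
\omega_j=\sum_{n\ge0}p^{-n}\,z_{j-n}^{\,p^n}\qquad\big(j\in\Z/(m+1)\big).
\end{equation}

\begin{prop}\label{model}
There is a coordinate $\tau$ over $k$ with $x(C(Y,\s),\tau)=\sum_{j=0}^me_jz_j$. In particular, the $z_j$ have coefficients in $k$.
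\end{prop}

\begin{proof}
Write $\tau_{\log}=\sum s_{\xi,j}\,\xi_j$. This means that $h\in H$, regarded as an element of $L[[H]]$, equals
\[
\prod_\xi\exp\Big(\sum_j\sigma^j(\xi(h))\,s_{\xi,j}\Big).
\]
For each $\xi$, define $t_{\xi,j}$ from $s_{\xi,j}$ by \eqref{cyclic}. Put $\tau=\sum t_{\xi,j}\,\xi_j$.

\emph{The coordinate $\tau$ is defined over $k$.} Let $\lambda\in k$ be a root of unity of order prime to $p$. Then $\sigma(\lambda)=\lambda^p$, so
\[
\exp\Big(\sum_j\sigma^j(\lambda)\,s_{\xi,j}\Big)=\prod_j\AH\big(\sigma^j(\lambda)\,t_{\xi,j}\big)\ \in\ 1+(t)\,k[[t]].
\]
Such roots of unity span $k$ over $\Z_p$. By the binomial series, the group $1+(t)k[[t]]$ is closed under $\Z_p$-powers. Hence every $h\in H$ lies in $k[[t]]$. The linear part of the substitution expressing the $T_i-1$ in terms of the $t_{\xi,j}$ is invertible over $k$. So $k[[t]]=k[[H]]$, as claimed.

\emph{Computation of $x$.} Work over $L$. Start from $\tau_{\log}$, where $x=\mu$ by Proposition \ref{chern}. Replace the $s_{\xi,j}$ by the $t_{\xi,j}$ one at a time.

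At each stage, let $\rho\colon L[[H]]\to\Lambda_L^{\rm even}$ be the homomorphism that sends the current coefficient of $\xi_j$ in the coordinate to $\partial x/\partial\xi_j$. By Lemma \ref{change}, replacing $s_{\xi,j}$ by $t_{\xi,j}$ adds $\rho(t_{\xi,j}-s_{\xi,j})\,\xi_j$ to $x$.

First treat $\xi=u_i$ and $\xi=v_i$. Here $\rho(s_{\xi,j})$ is $-e_jv_{i,j}$ or $e_ju_{i,j}$, which has square zero. The unique nilpotent solution of \eqref{cyclic} is then $\rho(t_{\xi,j})=\rho(s_{\xi,j})$. So these replacements change neither $x$ nor $\rho$.

Now treat $\xi=e$. We have $\rho(s_{e,j})=\omega_j$, and hence $\rho(t_{e,j})=z_j$. The $j$th replacement changes the term $e_j\omega_j$ of $x$ into $e_jz_j$. No $\omega_j$ or $z_j$ involves $e_0,\dots,e_m$. Therefore the restriction of $\rho$ to $L[[s_{e,0},\dots,s_{e,m}]]$ is unchanged, and we may continue. At the end, $x=\sum e_jz_j$.
\end{proof}

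\subsection{A direct summand}
From now on $x=\sum e_jz_j$. For each $(i,j)$, multiplication by $x$ preserves the degree in $u_{i,j}$ minus the degree in $v_{i,j}$. So $(\Lambda_k,x\wedge)$ splits as a filtered complex according to these differences. Put
\[
\beta=\prod_{0<j<m}u_{2p-1,j}\cdot\prod_{i=1}^{2p-1}u_{i,m}.
\]
The summand containing $\beta$ is $\Lambda(e_0,\dots,e_m)\otimes A\beta$, where $A$ is the $k$-algebra on the square-zero variables
\[
y_{i,0}\quad(1\le i\le2p-1),\qquad\qquad y_{i,j}\quad(1\le i\le2p-2,\ \ 0<j<m).
\]
The remaining $y_{i,j}$ act as zero on this summand. We set them equal to zero, and regard $\omega_j$ and $z_j$ as elements of $A$.

Say that $y_{i,j}$ has \emph{level} $j$ and \emph{weight} $p^j$. The \emph{length} of a monomial in $A$ is its number of factors, which is half its exterior degree. The product $\Omega$ of all the variables of $A$ has weight
\[
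(2p-1)+(2p-2)(p+\dots+p^{m-1})=2p^m-1 .
\]

In $A$, the equations \eqref{zdef} reduce to
\begin{equation}\label{triangular}
\omega_j=\sum_{n=0}^jp^{-n}z_{j-n}^{\,p^n}\qquad(0\le j\le m).
\end{equation}
Indeed, the solution of \eqref{triangular} has $z_j$ homogeneous of weight $p^j$. The additional terms in \eqref{zdef} then have weight at least $p^{m+1}>2p^m-1$, so they vanish. By uniqueness, the two solutions agree. Note also that $z_j=\omega_j+(\text{terms of length}>1)$.

\begin{lemma}\label{nonzero}
The element $z_m$ does not lie in the ideal $(p,z_0,\dots,z_{m-1})$ of $A$.
\end{lemma}

\begin{proof}
Summing \eqref{zdef} over $j$ and exponentiating gives
\[
\prod_{j=0}^m\AH(z_j)=\exp\Big(\sum_j\omega_j\Big)=\prod_{i,j}(1+y_{i,j}).
\]
In $A/p$, every element without constant term has $p$th power zero. So $\AH(z_j)=\sum_{n<p}z_j^n/n!$ there. The base $p$ digits of $2p^m-1$, starting from the units digit, are $p-1,\dots,p-1,1$. Comparing the terms of weight $2p^m-1$ gives
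\[
(z_0\cdots z_{m-1})^{p-1}z_m=\big((p-1)!\big)^m\,\Omega\ne0\qquad\text{in }A/p .
\]
But $(z_0\cdots z_{m-1})^{p-1}$ annihilates $z_0,\dots,z_{m-1}$ in $A/p$.
\end{proof}

\begin{lemma}\label{length}
Put $\ell=1+m(p-1)$. Every monomial of weight $p^m$ in $A$ has length at most $\ell$. Moreover,
\[
z_m=\zeta+\sum_{0<j<m}a_jz_j ,
\]
where $a_j\in A$ has weight $p^m-p^j$, and $\zeta$ is a combination of monomials of weight $p^m$ and length exactly $\ell$.
\end{lemma}

\begin{proof}
Take a monomial of weight $p^m$ with $n_i$ factors of level $i$. Let $j$ be its lowest level. Then $p$ divides $n_j$ and $0<n_j<2p$, so $n_j=p$. For $j<i<m$, we find successively that $p$ divides $n_i+1$. Since $n_i\le2p-2$, this gives $n_i=p-1$. So the length is $1+(m-j)(p-1)$. This is at most $\ell$, with equality exactly when $j=0$.

Suppose that $j>0$. Write $\omega_j=\omega'+\omega''$, where $\omega'$ is the sum of the $p$ variables of level $j$ in our monomial, and $\omega''$ is the sum of the other $p-2$. Then $(\omega'')^{p-1}=0$, so $\omega_j$ divides $(\omega')^{p-1}$. If $y$ is one of the $p$ variables, then $y(\omega')^{p-1}$ is $(p-1)!$ times their product.

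Hence our monomial equals $\omega_ja$ for some $a$ that is homogeneous in both weight and length. Modulo $z_j$, it is congruent to $(\omega_j-z_j)a$, which is a combination of longer monomials of the same weight. Applying this reduction repeatedly to $z_m$ gives the stated expression.
\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
By Theorem \ref{C}, each of (1) and (2) implies (3). The three-torus realizes $r=3$. So let $m\ge1$, let $Y$ be as above, and put
\[
r=2\ell+1=3+2m(p-1).
\]
By Lemma \ref{compare} and Proposition \ref{model}, the spectral sequences \eqref{ss} over $k$ and over $k/p$ are those of multiplication by $x$. We work in the summand containing $\beta$, and write $F^n$ for its part of exterior degree at least $n$.

Put $\mathbf e=e_0\cdots e_m$ and $\hat e_j=\partial\mathbf e/\partial e_j$, so that $e_i\hat e_j=\delta_{ij}\mathbf e$. Define
\[
w=\Big(\hat e_m-\sum_{0<j<m}a_j\hat e_j\Big)\beta,\qquad n=m+\deg\beta .
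\]
Then $w\in F^n$. By Lemma \ref{length}, $xw=\zeta\,\mathbf e\beta$, which has exterior degree $n+r$. So $w$ defines a class in $E^r$ over $k$, and its reduction defines a class in $E^r$ over $k/p$.

Suppose that $d_r[w]=0$ over $k/p$. Then, over $k/p$, there is $w'\in F^{n+1}$ with
\[
xw-xw'\in F^{n+r+1}.
\]
Consider the part of weight $p^m$ in the coefficient of $\mathbf e\beta$. For an element of $F^{n+r+1}$ this part vanishes, by the length bound in Lemma \ref{length}. Therefore
\[
\zeta=\sum_{j=0}^ma_j'z_j\qquad\text{in }A/p,
\]
where $a'_j$ is the part of weight $p^m-p^j$ in the coefficient of $\hat e_j\beta$ in $w'$.

Now $a'_m$ has weight zero, so it is a constant. It vanishes because $w'\in F^{n+1}$, while $\hat e_m\beta$ has degree $n$. Thus $\zeta$, and hence $z_m$, lies in $(p,z_0,\dots,z_{m-1})$. This contradicts Lemma \ref{nonzero}.

So $d_r[w]\ne0$ over $k/p$, and therefore also over $k$. The extensions $\F_p\subset k/p$ and $\Z_{(p)}\subset k$ are flat. Hence $d_r\ne0$ over $\F_p$ and over $\Z_{(p)}$, which proves (1) and (2).

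Over $\F_p$, the page $E^4$ is cup homology. So the total dimension of $E^\infty$ is strictly smaller than that of cup homology. Both have Euler characteristic zero, so the strict inequality holds in each parity.

Finally, an integral isomorphism of either kind in the theorem would identify the sums of two consecutive graded pieces. By the universal coefficient theorem, the total dimensions over $\F_p$ would then be equal.
\end{proof}

\section{The example with $b_1=14$}

\begin{proof}[Proof of Theorem \ref{B}]
In Section \ref{examples}, take $p=2$, $m=1$ and $\theta^2=\theta+1$. The values of $\varphi$ on $1,\theta,\theta^2,\theta^3$ are $1,0,1,1$, so $\mu=\mu_{14}$. Over $k/2=\F_4$, we must compare multiplication by $e_0\omega_0+e_1\omega_1$ with multiplication by $e_0z_0+e_1z_1$, now on the whole exterior algebra.

For each pair $u,v$, with $y=uv$, we have $\Lambda(u,v)=\langle1,y\rangle\oplus\langle u\rangle\oplus\langle v\rangle$. So both complexes split into Koszul complexes of two elements on algebras $A_{a,c}$, for $0\le a,c\le3$. Here $A_{a,c}$ is the $\F_4$-algebra with $a$ square-zero variables of level $0$ and $c$ of level $1$. It occurs with multiplicity
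\[
\binom3a\binom3c2^{6-a-c}.
\]

The Koszul complex of two elements $f,g\in A_{a,c}$ has total homology of dimension $4\dim A_{a,c}/(f,g)$. Indeed, the annihilator of $(f,g)$ is dual to $A_{a,c}/(f,g)$ under the top coefficient pairing, and the Euler characteristic is zero.

For cup homology, $\dim A_{a,c}/(\omega_0,\omega_1)=q_aq_c$, where $(q_0,q_1,q_2,q_3)=(1,1,2,4)$. The total dimension is therefore
\[
4\,(8\cdot1+12\cdot1+6\cdot2+1\cdot4)^2=5184 .
\]

For $HF^\infty$, first suppose that $a,c\ge1$. Then $z_0$ and $z_1$ have square zero and independent linear parts, so they belong to a system of square-zero generators of $A_{a,c}$. The quotient has dimension $2^{a+c-2}=q_aq_c$, as before.

Next suppose that $c=0$. By \eqref{triangular}, $z_0=\omega_0$ and $z_1=\sum_{i<i'}y_{i,0}y_{i',0}$. For $a\le2$ we have $z_1\in(\omega_0)$, so the quotient is unchanged. For $a=3$, the element $z_1$ spans the top degree of the four-dimensional algebra $A_{3,0}/(\omega_0)$, so the dimension drops from $4$ to $3$. The case $a=0$ is symmetric.

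Each of $A_{3,0}$ and $A_{0,3}$ occurs $8$ times. Hence the total dimension of $HF^\infty$ is $5184-16\cdot4=5120$. Halving the two totals gives $2592$ and $2560$ in each degree.

The formula of Theorem \ref{C} gives $x_{Y\#Y'}=x_Y+x_{Y'}$. So both total dimensions are multiplicative under connected sum, and the last statement follows from $5120/5184=80/81$.
\end{proof}

We do not know whether $14$ is the smallest first Betti number of a counterexample.

\end{document}
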